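\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\WW}{\mathbb W}
\newcommand{\MM}{\mathbb M}
\newcommand{\lo}{\Pi_{\rm lo}}
\newcommand{\hi}{\Pi_{\rm hi}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\av}{av}

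\title[Asymptotic stability of 3D capillary-gravity waves]{Asymptotic Stability of Solitary Capillary-Gravity Water Waves in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gui, Lai, Liu, Wei and Yang showed that small fully localized water waves with strong surface tension are orbitally stable while the free surface stays bounded in $H^3$. We prove that under this a priori bound the waves are asymptotically stable. A global regular solution that starts near such a wave in the energy space converges, modulo translations, to a single solitary wave with a nearby velocity. The convergence is strong, in the energy norm, on the discs $|x|\le\theta t$, where $\theta$ is any prescribed speed below that of long linear waves. No localization or symmetry of the perturbation is assumed. The proof combines a Morawetz inequality, derived with the Airy function of the time-averaged stress, with a rigidity argument in the KP-I limit.
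\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of a three-dimensional ideal fluid near a solitary wave. The fluid occupies
\[
\Omega(t)=\{(x,x_3)\in\R^2\times\R:\ -1<x_3<\eta(t,x)\},
\]
and its velocity is the gradient of a harmonic potential $\Phi$ with $\partial_{x_3}\Phi=0$ on the bottom. Density, gravity and depth equal one, and the surface tension is strong:
\[
\beta:=\sigma-\tfrac13>0 .
\]
Write $\nabla$ for the horizontal gradient, $\xi$ for the trace of $\Phi$ on the surface, and $G(\eta)$ for the Dirichlet-to-Neumann operator. The equations of motion are
\begin{equation}\label{WW}
\begin{cases}
\eta_t=G(\eta)\xi,\\[2pt]
\xi_t=-\eta-\dfrac12|\nabla\xi|^2+\dfrac{(G(\eta)\xi+\nabla\eta\cdot\nabla\xi)^2}{2(1+|\nabla\eta|^2)}+\sigma\Div\dfrac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}} .
\end{cases}
\end{equation}
The energy and the horizontal momentum of $u=(\eta,\xi)$ are
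\[
\cH(u)=\int_{\R^2}\Big(\frac12\xi G(\eta)\xi+\frac12\eta^2+\sigma\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)dx,\qquad
\cP(u)=\int_{\R^2}\eta\nabla\xi\,dx .
\]
The energy space is $\mathscr F=H^1\times H^{1/2}_*$, where $H^{1/2}_*$ consists of the functions, modulo constants, with $\nabla\xi\in H^{-1/2}$. Solitary waves of velocity $\mathbf c\in\R^2$ are critical points of $\cH-\mathbf c\cdot\cP$.

Fully localized solitary waves were first found by Groves and Sun \cite{GS}. Buffoni, Groves, Sun and Wahl\'en \cite{BGSW} obtained such waves as constrained minimizers and proved that the set of minimizers is conditionally stable. Gui, Lai, Liu, Wei and Yang \cite{G1} constructed waves modelled on the KP-I lump
\[
Q=\partial_1q,\qquad q(x)=-\frac{8\beta x_1}{|x|^2+3\beta}.
\]
Their result, with the estimates recorded in \cite[Section 3]{G2}, is as follows. For small $\ep>0$ there is a solitary wave $\bar u_\ep=(\bar\eta_\ep,\bar\xi_\ep)$ of velocity $(c,0)$, $c=(1+\ep^2)^{-1/2}$, such that
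\begin{equation}\label{waves}
\begin{gathered}
\bar\eta_\ep=\ep^2(Q+\psi_\ep)(\ep x_1,\ep^2x_2),\qquad \bar\xi_\ep=\ep(q+\phi_\ep)(\ep x_1,\ep^2x_2),\\
\sum_{j=0}^3\|\nabla_\ep^j\psi_\ep\|_{L^2}+\sum_{j=1}^3\|\nabla_\ep^j\phi_\ep\|_{L^2}\le C\ep,\qquad\nabla_\ep=(\partial_1,\ep\partial_2).
\end{gathered}
\end{equation}
The wave is \emph{symmetric}: $\bar\eta_\ep$ is even in both variables, and $\bar\xi_\ep$ is odd in $x_1$ and even in $x_2$. (The profile used in \cite{G1,G2} differs from $q$ by $O(\ep^2)$ in these norms.) In \cite[Theorem 1.1]{G2} the same authors proved, by the method of Grillakis--Shatah--Strauss \cite{GSS} and Mielke \cite{Mi}, that $\bar u_\ep$ is orbitally stable in $\mathscr F$ among solutions whose surface obeys a priori bounds in $H^3$ and $W^{1,\infty}$.

Orbital stability does not say whether the perturbation leaves the wave, or whether the velocity of the wave settles down. For model equations such questions have been answered by Martel and Merle \cite{MM} (generalized KdV), Mizumachi \cite{Miz} (KP-II line solitons) and many others. For the full water wave problem, Pego and Sun \cite{PS} proved linear asymptotic stability of small two-dimensional gravity solitary waves. We know of no published asymptotic stability result for fully localized water waves. The purpose of this paper is to prove one.

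We call a solution \emph{regular} if it is continuous in time with values in $\mathscr F$ and $(\eta,\nabla\xi)$ is continuous with values in $H^3\times H^{3/2}$. This is less regularity than the Cauchy theory of \cite{ABZ} provides. To compare flows in different domains we put
\begin{equation}\label{flat}
\varphi(x,s)=\Phi\big(x,-1+s(1+\eta(x))\big),\qquad U=(\nabla\varphi,\partial_s\varphi),\qquad 0<s<1 .
\end{equation}
By Lemma \ref{lem:hess} below, $\bar u_\ep$ lies on a locally unique smooth branch of symmetric waves parametrized by the speed. Rotating these gives a solitary wave $\bar u_{\mathbf c}$ for each velocity $\mathbf c$ near $(c,0)$.

\begin{theorem}\label{main}
Let $\sigma>1/3$. There is $\ep_0>0$ such that for all $\ep\in(0,\ep_0)$, $R>0$ and $\theta\in(c,1)$, where $c=(1+\ep^2)^{-1/2}$, there are $\delta_0,C>0$ with the following property. Let $u=(\eta,\xi)$ be a regular solution of \eqref{WW} on $[0,\infty)$ with
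\begin{equation}\label{hyp}
\sup_{t\ge0}\|\eta(t)\|_{H^3}\le R,\qquad\delta:=\|u(0)-\bar u_\ep\|_{\mathscr F}\le\delta_0 .
\end{equation}
Then:
\begin{enumerate}
\item[(i)] $\inf_{x_0\in\R^2}\|u(t,\cdot+x_0)-\bar u_\ep\|_{\mathscr F}\le C\delta$ for all $t\ge0$.
\item[(ii)] There are $\mathbf c_\infty\in\R^2$ with $|\mathbf c_\infty-(c,0)|\le C\delta$ and $a\in C^1([0,\infty);\R^2)$ such that, as $t\to\infty$,
\[
\dot a(t)\to\mathbf c_\infty,\qquad u(t,\cdot+a(t))\rightharpoonup\bar u_{\mathbf c_\infty}\quad\text{weakly in }\mathscr F .
\]
\item[(iii)] The convergence is strong on the discs $B_{\theta t}=\{|x|<\theta t\}$:
\[
\|\eta(t)-\bar\eta_{\mathbf c_\infty}(\cdot-a(t))\|_{H^1(B_{\theta t})}+\|U(t)-\bar U_{\mathbf c_\infty}(\cdot-a(t))\|_{L^2(B_{\theta t}\times(0,1))}\to0 .
\]
\end{enumerate}
\end{theorem}

Part (i) is the orbital stability of \cite{G2}, which we recover along the way. Parts (ii) and (iii) are the new assertions. The threshold $1$ for $\theta$ is the infimum of the linear group speeds. Like the results of \cite{BGSW,G2}, the theorem is conditional: we prove neither global existence nor the $H^3$ bound. No bound on a higher norm of $\xi$ is assumed, and regularity serves only to justify the local conservation laws.

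Two difficulties arise. The first concerns the radiation. Morawetz inequalities based on the momentum density were proved for two-dimensional water waves by Alazard, Ifrim and Tataru \cite{AIT1,AIT2}. With two horizontal variables, a bounded radial multiplier produces the angular component of the stress. Its quadratic part is degenerate and cannot absorb the cubic terms. We show that the stress is nevertheless almost nonnegative on average. Its time integral is nearly divergence free, so it is nearly the cofactor matrix of the Hessian of an Airy function. Wherever this Hessian is small, the waves have small amplitude and the cubic terms are harmless. A sup-convolution sees the Hessian only at such points. Sup-convolutions are borrowed from the theory of viscosity solutions \cite{J}, and multipliers depending on $x/t$ from scattering theory \cite{Gr}. Serre \cite{Se} uses convexity and divergence-free tensors for a different purpose.

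The second difficulty is that part of the perturbation might travel with the wave forever. As in \cite{MM}, we exclude this by a rigidity argument. We apply it to the time-averaged covariance of the perturbation, so that no limiting solution has to be constructed. A virial identity makes the covariance survive the limit $\ep\to0$, where it would produce an eigenfunction of the linearized KP-I flow. We show that there is none.

Section 2 sets up the Hamiltonian formulation and the local conservation laws. Section 3 contains the spectral analysis and the proof of (i). Section 4 proves the Morawetz inequality, and Section 5 completes the proof of the theorem. Two technical lemmas are proved in the Appendix. Apart from classical tools, we use only \eqref{waves} and the theorem of Liu and Wei stated in Section 3.

\section{Hamiltonian Formulation and Local Conservation Laws}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the real inner product of $L^2$. The Fourier transform is unitary, and a multiplier has the same name as its symbol. The Wiener algebra $\WW$ has the norm $\|\hat f\|_{L^1}$. We work with states satisfying
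\begin{equation}\label{small}
\|\eta\|_{H^{5/2}}+\|\xi\|_{H^{1/2}_*}\le\kappa_0,
\end{equation}
where $\kappa_0$ is a small constant depending only on $\sigma$.

We regard $U$ in \eqref{flat} as a function of $x$ with values in $L^2((0,1);\R^3)$. Thus $|U|$ and $U\cdot U'$ include the integration in $s$. The energy density is
\[
h=\tfrac12U\cdot\mathbf AU+\tfrac12\eta^2+\sigma\big(\sqrt{1+|\nabla\eta|^2}-1\big),
\]
where the symmetric matrix $\mathbf A=I+\mathbf B$ is defined by
\[
U\cdot\mathbf AU=\int_0^1\Big((1+\eta)|\nabla\varphi|^2-2s\varphi_s\nabla\eta\cdot\nabla\varphi+\frac{1+s^2|\nabla\eta|^2}{1+\eta}\varphi_s^2\Big)ds .
\]
It is comparable to $e=\eta^2+|\nabla\eta|^2+|U|^2$. Let $h_\eta$ and $h_{\nabla\eta}$ be its partial derivatives at fixed $U$. Hamilton's equations $\eta_t=D_\xi\cH$, $\xi_t=-D_\eta\cH$ read
\begin{equation}\label{weak}
\int\eta_t\,\psi|_{s=1}\,dx=\int\mathbf AU\cdot\nabla_{x,s}\psi\,dx\quad(\psi\in H^1),\qquad\xi_t=-h_\eta+\Div h_{\nabla\eta}.
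\end{equation}

Put $G_0=|k|\tanh|k|$, $\Lambda=(1+\sigma|k|^2)^{1/2}$, $\omega=\Lambda G_0^{1/2}$, and
\[
Z=Z_1+iZ_2=\Lambda\eta+iG_0^{1/2}\xi .
\]
This identifies $\mathscr F$ with $L^2(\R^2;\mathbb C)$, and regular solutions are those with $Z\in C_tH^2$. In this variable,
\begin{equation}\label{Zeq}
Z_t=-i\omega\,D\cH(Z),\qquad\cP=\tfrac12\big\langle\tfrac k\omega Z,Z\big\rangle .
\end{equation}

The gradient of the harmonic extension of $\xi$ to the flat strip is $U_0=\cT Z_2$, where
\[
\cT(k)=\frac{\big(ik\cosh s|k|,\ |k|\sinh s|k|\big)}{G_0^{1/2}\cosh|k|}.
\]
We have $|\cT|=1$ and $|\nabla_k\cT|\le C/|k|$, and $G_0^{1/2}\cT$ is smooth and vanishes at $k=0$. Let $\mathbb P$ be the orthogonal projection onto the gradients of functions vanishing at $s=1$. Its symbol is the projection onto $\{(ik\psi,\psi'):\psi(1)=0\}$, which is Lipschitz in $k$ by Poincar\'e's inequality. Since $\mathbb P\mathbf AU=\mathbb PU_0=0$ and $U-U_0$ lies in the range of $\mathbb P$,
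\begin{equation}\label{U}
U=U_0-\mathbb PY=(I+\mathbb P\mathbf B)^{-1}U_0,\qquad Y:=\mathbf BU,\qquad Z_2=\cT^*U .
\end{equation}
Hence \eqref{weak} can be written as
\begin{equation}\label{semi}
\eta_t=G_0\xi+\mathcal N_1,\quad\xi_t=-\Lambda^2\eta+\mathcal N_2,\qquad\mathcal N_1=G_0^{1/2}\cT^*Y,\quad\mathcal N_2=f_0+\Div f_1,
\end{equation}
with $|Y|\le C(|\eta|+|\nabla\eta|)|U|$ and $|f_0|+|f_1|\le Ce$.

We need the following form of the classical momentum law \cite{BO}.

\begin{lemma}\label{lem:mom}
For a regular solution, $m=\eta\nabla\xi$ satisfies $\partial_tm+\Div S=0$, where $S=S^0-\Div(\eta h_{\nabla\eta})I$ and
\[
S^0_{jl}=\int_0^1\partial_j\varphi\,(\mathbf AU)_l\,ds+\partial_j\eta\,h_{\partial_l\eta}+(\eta h_\eta+\nabla\eta\cdot h_{\nabla\eta}-h)\delta_{jl}.
\]
The matrix $S^0$ is symmetric, and $S^0=S_2(\eta,U)+O((|\eta|+|\nabla\eta|)e)$ with
\[
S_2(\eta,U)=\int_0^1\nabla\varphi\otimes\nabla\varphi\,ds+\sigma\nabla\eta\otimes\nabla\eta+\tfrac12(\eta^2+\sigma|\nabla\eta|^2-|U|^2)I .
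\]
Moreover $m=m^0+\nabla m^1$, where $m^0$ and $m^1$ are bounded pointwise bilinear expressions in $(\eta,\nabla\eta)$ and $U$. The same identity holds with $U_0$ in place of $U$.
\end{lemma}

\begin{proof}
For a test vector field $X(x)$, \eqref{weak} gives
\[
\frac d{dt}\int X\cdot m=\int\mathbf AU\cdot\nabla_{x,s}(X\cdot\nabla\varphi)+h_\eta\Div(\eta X)+h_{\nabla\eta}\cdot\nabla\Div(\eta X).
\]
The terms in which $X$ is not differentiated add up to $\int X\cdot\nabla h=-\int h\Div X$. The others give the remaining terms of $S$. Symmetry and the expansion follow from the formula for $h$. Finally, insert $\xi=\int_0^1(\varphi+s\varphi_s)ds$, which holds for any extension $\varphi$ of $\xi$, and take $m^1=\eta\int_0^1s\varphi_s\,ds$.
\end{proof}

The energy flux is not bounded by the energy. The following substitute is proved in the Appendix.

\begin{lemma}\label{lem:flux}
If a regular solution satisfies \eqref{small} on $[t,t']$ and $W(t,x)$ is bounded and Lipschitz, then
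\[
\Big|\int Wh\,dx\Big|_t^{t'}\Big|\le C(1+t'-t)\|\nabla_{t,x}W\|_{L^\infty([t,t']\times\R^2)} .
\]
\end{lemma}

In particular $\cH$ and $\cP$ are conserved. We shall use Lemma \ref{lem:flux} together with an elementary fact. Suppose that $\liminf_{t\to\infty}J(t)\ge0$ and $|J(t')-J(t)|\le C(1+t'-t)/t$ for $t'\ge t\ge1$. Then
\begin{equation}\label{taub}
\frac1T\int_T^{2T}J\,dt\to0\ \text{ along }T=2^j\quad\Longrightarrow\quad J(t)\to0 .
\end{equation}
Indeed, a positive value of $J$ at a large time $t$ persists, up to a factor two, on an interval of length comparable to $t$.

Next we introduce the virial functional. Let $\hat k=k/|k|$ and
\begin{gather*}
\Theta_1=\frac{\sigma|k|^2}{1+\sigma|k|^2},\qquad\Theta_2=\frac12+\frac{|k|}{\sinh2|k|},\qquad\Theta=\Theta_1+\Theta_2=\frac{k\cdot\nabla\omega}{\omega},\\
(\mu_{jl})=\tfrac12I+\tfrac12(\Theta_1-\Theta_2)\hat k\otimes\hat k,\qquad\mu=\mu_{11}+\mu_{22}.
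\end{gather*}
The horizontal part of $\cT$ has squared norm $\Theta_2$. Therefore
\begin{equation}\label{S2}
\int S_2(\eta,U_0)\,dx=\frac12\int\Theta\,\hat k\otimes\hat k\,|\hat Z|^2dk+\int(\mu_{jl})\big(|\hat Z_1|^2-|\hat Z_2|^2\big)dk .
\end{equation}
Comparing the power series of the reciprocals for $r^2<3$ gives $2r/\sinh2r\ge(1-r^2/3)/(1+r^2/3)$. Thus $\Theta-1\ge\beta|k|^2(1+\sigma|k|^2)^{-2}$, while $\Theta\to3/2$ at infinity. Since $\Theta-1=k\cdot\nabla\log(\omega/|k|)$, we obtain
\begin{equation}\label{disp}
\Theta-1\asymp1-|k|/\omega\asymp\min(|k|^2,1).
\end{equation}
Define
\[
\cV(u)=\int\tr S^0\,dx+\int\big(\mathbf AU\cdot\mu U-h_\eta\,\mu\eta-h_{\nabla\eta}\cdot\nabla\mu\eta\big)dx .
\]
Formally, $\cV$ is the time derivative of $\int(x\cdot m+\xi\,\mu\eta)dx$.

\begin{lemma}\label{lem:multi}
The quadratic parts of $\cH$ and $\cV$ are $\frac12\|Z\|^2$ and $\frac12\langle\Theta Z,Z\rangle$. For $\|Z_1\|_\WW$ small, the rest of each functional is a convergent sum over $j\ge3$ of translation invariant $j$-linear forms in $Z_1,Z_2$. These have degree at most two in $Z_2$, and their symbols are bounded by $C^j$. If every frequency $k$ is replaced by $(\ep k_1,\ep^2k_2)$, the cubic symbols converge almost everywhere as $\ep\to0$.
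\end{lemma}

\begin{proof}
The first statement follows from \eqref{S2}. For the others, insert the Neumann series for \eqref{U}. The integrands are analytic in $(\eta,\nabla\eta)$ and at most quadratic in $U$. The symbols are built from $\Lambda^{-1}$, $ik\Lambda^{-1}$, $\cT$, $\mathbb P$ and $\mu$. Each of these is bounded and has a limit along $(\ep k_1,\ep^2k_2)$ when $k_1\ne0$.
\end{proof}

By Young's inequality, a $j$-linear term is bounded by $C^j$ times the $L^2$ norms of any two arguments and the $\WW$ norms of the others. Likewise, $D\cH$ is analytic near $0$ as a map of $H^2$ into itself. Now expand $\cH(\bar Z+v)$, $\cV(\bar Z+v)$ or $D\cH(\bar Z+v)y$ in $v$, where $\bar Z,y\in L^2\cap\WW$. Since $\im v$ occurs at most twice in each term,
\begin{equation}\label{taylor}
\begin{aligned}
&\text{the terms of order $\ge2$ sum to }O(\|v\|^2),\\
&\text{the terms of order $\ge3$ sum to }O(\|\re v\|_\WW\|v\|^2).
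\end{aligned}
\end{equation}

\section{Spectral Analysis of the Lump and of the Solitary Waves}

\subsection{The linearized KP-I flow}
Let $\cL_0$ have the symbol $1+\beta k_1^2+k_2^2/k_1^2$. The lump solves $\cL_0Q+\frac32Q^2=0$, and we put $\cL=\cL_0+3Q$. Let $E$ be the space of real functions with $\|\phi\|_E^2=\langle\cL_0\phi,\phi\rangle<\infty$, so that $E\subset L^2\subset E^*$. The symbol of $\cL_0$ dominates $1+|k|$. Hence $Q:E\to E^*$ is compact, and elements of $\ker\cL$ are smooth and decay at infinity. After rescaling, Theorems 1 and 2 of Liu and Wei \cite{LW} therefore state:
\begin{equation}\label{LW}
\ker\cL=\operatorname{span}\{\partial_1Q,\partial_2Q\},\quad\text{and $\cL$ has exactly one negative eigenvalue.}
\end{equation}
The function $Q_r=rQ(r^{1/2}x_1,rx_2)$ solves $(\cL_0+r-1)Q_r+\frac32Q_r^2=0$. Differentiating at $r=1$ gives
\begin{equation}\label{slope0}
\langle\cL^{-1}Q,Q\rangle=-\tfrac14\|Q\|^2<0 .
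\end{equation}

We also have to exclude eigenvalues embedded in the continuous spectrum. The proof uses Agmon's bootstrap \cite{Ag} and the Hirota form of the linearized equation, which also underlies \cite{LW}.

\begin{lemma}\label{lem:emb}
If $\nu\in\R\setminus\{0\}$ and $\phi\in L^2(\R^2;\mathbb C)$ satisfies $\partial_1\cL\phi=i\nu\phi$, then $\phi=0$.
\end{lemma}

\begin{proof}
By scaling we may take $\beta=1$, so that $Q=-4\partial_1^2\log\tau$ with $\tau=|x|^2+3$. The equation means
\[
p\,\hat\phi=-3k_1^2\,\widehat{Q\phi},\qquad p(k)=k_1^4+k_1^2+k_2^2-\nu k_1 .
\]
The polynomial $p$ is strictly convex and has a negative minimum. Thus $\mathcal C=\{p=0\}$ is a smooth closed curve, and $\nabla p\ne0$ on $\mathcal C$.

Since $|Q|\le C/\tau$, we have $\widehat{Q\phi}\in H^2$. This continuous function vanishes on $\mathcal C$, because $\hat\phi\in L^2$. Put $\hat w=3\widehat{Q\phi}/p$, so that $\phi=\partial_1^2w$. By Hardy's inequality, division by $p$ maps the functions in $H^{j+2}$ that vanish on $\mathcal C$ into $H^{j+1}$. So $\hat\phi\in H^j$ implies $\hat w,\hat\phi\in H^{j+1}$. Hence $\hat w$ lies in every $H^j$.

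The function $w$ solves $p(-i\nabla)w=3Q\partial_1^2w$. For $\psi=\tau w$ this becomes
\[
\tau\,p(-i\nabla)\psi-2x_1(4\partial_1^3\psi-2\partial_1\psi+i\nu\psi)+4x_2\partial_2\psi+12\partial_1^2\psi-4\psi=0 .
\]
Its Fourier transform is
\[
(3-\Delta)(p\hat\psi)-2\Div(\hat\psi\nabla p)-\hat\psi\Delta p=0 .
\]
Consequently the smooth function $f=p^2\hat\psi$ satisfies, off $\mathcal C$,
\begin{equation}\label{schr}
\Delta f=\Big(3+\frac{2|\nabla p|^2}{p^2}-\frac{2\Delta p}{p}\Big)f .
\end{equation}
On $\{p<0\}$ the potential is positive, and $f=0$ on the boundary. Therefore $f=0$ on $\{p<0\}$, and $f$ vanishes to infinite order on $\mathcal C$.

To cross $\mathcal C$ we use the inequality $\int|F|^2e^\Psi\Delta\Psi\le4\int|\bar\partial F|^2e^\Psi$ and its counterpart for $\partial$. Both follow by integration by parts (compare \cite{Ho}). Take $\Psi=-j\log p$. For a small $p_0>0$ we have $\Delta\Psi\ge j/(Cp^2)$ on $\{0<p<2p_0\}$. Applying the two inequalities in turn gives
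\[
j^2\int|F|^2p^{-j-4}\le C\int|\Delta F|^2p^{-j}
\]
for smooth $F$ supported in $\{0\le p<2p_0\}$. Let $F$ be $f$ times a cutoff equal to one on $\{p\le p_0\}$. By \eqref{schr}, $\int|F|^2p^{-j-4}\le Cp_0^{-j}$ for large $j$. Letting $j\to\infty$, we find $f=0$ on $\{p<p_0\}$. As $f$ is analytic on the connected set $\{p>0\}$, it vanishes identically.
\end{proof}

Let $\mathscr D$ be the space of real functions whose Fourier transform lies in $C_c^\infty(\{k_1\ne0\})$. Fix $\zeta_1,\zeta_2\in\mathscr D$ with $\langle\zeta_j,\partial_lQ\rangle=\delta_{jl}$, and set
\[
\pi\phi=\phi-\sum_j\langle\phi,\zeta_j\rangle\partial_jQ,\qquad B=\pi\partial_1\cL,\qquad B'=-\cL\partial_1\pi',
\]
where $\pi'$ is the transpose of $\pi$. The next statement is a variant of the RAGE theorem.

\begin{prop}\label{prop:rigid}
Let $\Gamma$ be a compact symmetric bilinear form on $E^*$. Suppose that $\Gamma(f,\cdot)=0$ for $f\in\{\zeta_1,\zeta_2,\partial_1q,\partial_2q\}$, and that
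\begin{equation}\label{inv}
\Gamma(B'f,f')+\Gamma(f,B'f')=0\qquad(f,f'\in\mathscr D).
\end{equation}
Then $\Gamma=0$.
\end{prop}

\begin{proof}
Let $E_0\subset E$ be the annihilator of these four functions. By \eqref{LW} and \eqref{slope0}, $\langle\cL\cdot,\cdot\rangle$ is an equivalent inner product on $E_0$.

The operator $\partial_1\cL_0$ is skew-adjoint on $E$ and on $E^*$, with core $\mathscr D$. We have
\[
\|\partial_1(Q\phi)\|_E\le C(\|\phi\|_E+\|\partial_1\phi\|_E),\qquad\|Q\partial_1f\|_{E^*}\le C\|\partial_1\cL_0^{1/2}f\|_{E^*}.
\]
Thus $B$ on $E$ and $-B'$ on $E^*$ are perturbations of $\partial_1\cL_0$ with relative bound zero. For large real $|\lambda|$ the resolvents $(B-\lambda)^{-1}$ and $(B'-\lambda)^{-1}$ exist and are transposes of each other, and $\mathscr D$ is a core for $B'$.

The range of $B$ lies in $E_0$, since $\langle\partial_1\cL\phi,\partial_jq\rangle=-\langle\phi,\cL\partial_jQ\rangle=0$ and $\langle\partial_lQ,\partial_jq\rangle=0$. Hence the resolvents of $B$ preserve $E_0$. Also $\langle\cL B\phi,\phi\rangle=0$. It follows that $B$ is skew-adjoint on $E_0$, and $\mathcal U=(B+\lambda)(B-\lambda)^{-1}$ is orthogonal there.

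View $\Gamma$ as a map $E^*\to E_0$. Then \eqref{inv} says that $\mathcal U\Gamma\mathcal U'=\Gamma$. For $\phi\in E_0$, the functional $\mathcal U'\cL\,\mathcal U\phi-\cL\phi$ annihilates $E_0$, so it lies in the kernel of $\Gamma$. Hence the compact self-adjoint operator $\Gamma\cL$ on $E_0$ commutes with $\mathcal U$. If $\Gamma\ne0$, this operator is nonzero, and $\mathcal U$ has a nontrivial invariant subspace of finite dimension. We then find $\phi\ne0$ in the complexification of $E_0$ with
\[
\partial_1\cL\phi=i\nu\phi+\alpha\cdot\nabla Q,\qquad\nu\in\R,\ \alpha\in\mathbb C^2 .
\]
If $\nu\ne0$, Lemma \ref{lem:emb} gives $\phi=-\alpha\cdot\nabla Q/(i\nu)$, and then $\langle\phi,\zeta_j\rangle=0$ forces $\phi=0$. If $\nu=0$, then $\cL\phi=\alpha\cdot\nabla q$ annihilates $E_0$, and again $\phi=0$. Both cases are contradictory.
\end{proof}

\subsection{The long-wave limit}
Let $(\mathcal S_\ep F)(x)=\ep^2F(\ep x_1,\ep^2x_2)$. Let $f_+$ be the part of $f$ with frequencies in $\{k_1>0\}$, and let $L^2_+$ be the corresponding subspace.

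\begin{definition}
A sequence of symmetric solitary waves $\bar Z$ with velocities $(c,0)$ and parameters $\ep\to0$ is \emph{admissible} if
\[
\frac{1-c}{\ep^2}\to\frac12,\qquad\|\bar Z\|_{H^2}\to0,\qquad\bar F:=\mathcal S_\ep^{-1}\bar Z\to2Q_+\ \text{ in }L^2\cap\WW .
\]
\end{definition}

We suppress the index of the sequence. The waves \eqref{waves} are admissible along any sequence $\ep\to0$. Indeed, \eqref{waves} gives $\|\bar Z\|_{H^2}\le C\ep^{1/2}$. The contribution $Z'$ of $(\psi_\ep,\phi_\ep)$ satisfies $\|Z'\|\le C\ep^{3/2}$ and $\|\nabla^2Z'\|\le C\ep^{7/2}$. Hence $\|Z'\|_\WW\le C\ep^{5/2}$, and $\mathcal S_\ep^{-1}Z'\to0$ in $L^2\cap\WW$. The Fourier transform of the rescaled main part tends to $\hat Q+i|k_1|\hat q=2\widehat{Q_+}$ in $L^1\cap L^2$, by dominated convergence.

Put $\varpi(k)=\ep^{-1}\omega(\ep k_1,\ep^2k_2)$, and define the rescaled functionals
\begin{align*}
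\mathsf H(F)&=\ep^{-3}(\cH-c\cP_1)(\mathcal S_\ep F)=\tfrac12\langle nF,F\rangle+\mathsf N(F),\\
\mathsf V(F)&=\ep^{-3}(\cV-c\cP_1)(\mathcal S_\ep F)=\tfrac12\langle n'F,F\rangle+\mathsf N'(F),\\
\mathsf P_j(F)&=\ep^{-j}\cP_j(\mathcal S_\ep F)=\tfrac12\langle k_j\varpi^{-1}F,F\rangle,\qquad j=1,2 .
\end{align*}
Here $n=\ep^{-2}(1-ck_1/\varpi)$ and $n'=n+\ep^{-2}(\Theta(\ep k_1,\ep^2k_2)-1)$. The $j$-linear terms of $\mathsf N$ and $\mathsf N'$ have symbols bounded by $C^j\ep^{2(j-3)}$. So \eqref{taylor} holds for $\mathsf N$ and $\mathsf N'$ uniformly in $\ep$.

By \eqref{disp}, $1-ck_1/\omega\asymp\ep^2+\min(|k|^2,1)+\vartheta^2$, where $\vartheta\in(-\pi,\pi]$ is the polar angle of $k$. After rescaling this gives
\begin{equation}\label{nbounds}
1+\min(\ep^{-2},|k|)\le Cn,\qquad|k|/\varpi\le Cn^{1/2},\qquad n\le n'\le Cn .
\end{equation}
As $\ep\to0$ we have $\varpi\to|k_1|$, $n\to n_0:=\frac12\cL_0$ on $\{k_1>0\}$, and $n\to\infty$ on $\{k_1<0\}$. Also $n'/n$ converges almost everywhere. The map $\iota f=n_0^{-1/2}f_+$ is an isometry of $E^*$ onto $L^2_+$, and its transpose is $\iota^*V=\re(n_0^{-1/2}V_+)$.

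\begin{lemma}\label{lem:hess}
Along an admissible sequence the following hold.
\begin{enumerate}
\item[(a)] Let $y=y_\ep$ converge in $L^2$ and be bounded in $\WW$. If $M$ is one of $D^2\mathsf N(\bar F)$, $D^2\mathsf N'(\bar F)$, $D^3\mathsf N(\bar F)[y]$, then $n^{-1/2}Mn^{-1/2}$ converges in norm to a compact symmetric operator vanishing on $(L^2_+)^\perp$. In particular,
\[
K:=n^{-1/2}D^2\mathsf N(\bar F)n^{-1/2}\to3\iota Q\iota^* .
\]
\item[(b)] For small $\ep$, the operator $I+K$ is invertible on symmetric functions, and the inverses converge. Moreover,
\[
\|v\|^2\le C\,D^2\mathsf H(\bar F)[v,v]+C'\Big((D\mathsf P_1(\bar F)v)^2+\sum_j\langle v,\zeta_{j+}\rangle^2\Big).
\]
\item[(c)] For small $\ep$, the wave $\bar Z$ lies on a locally unique smooth branch $c\mapsto\bar Z_c\in H^2$ of symmetric solitary waves, with $\cP_1(\bar Z_c)>0$ and $\partial_c\cP_1(\bar Z_c)<0$.
\end{enumerate}
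\end{lemma}

\begin{proof}
(a) The terms with $j\ge4$ contribute $O(\ep^2)$. The cubic term gives a uniformly bounded operator on $L^2$. By \eqref{nbounds}, restricting both frequencies to $\{|k|\le r\}$ changes $n^{-1/2}Mn^{-1/2}$ by $O(r^{-1/2}+\ep)$. The restricted operators converge in the Hilbert--Schmidt norm, by Lemma \ref{lem:multi} and dominated convergence. It remains to identify the limit of $K$. The cubic part of $\cH$ is $\frac12\int U_0\cdot\mathbf B_1U_0$, where $\mathbf B_1$ is the linear part of $\mathbf B$. Its long-wave limit is $\frac12\int\eta(\partial_1\xi)^2$, which on $L^2_+$ becomes $\frac12\int(\re F)^3$.

(b) We have $D^2\mathsf H(\bar F)=n^{1/2}(I+K)n^{1/2}$. The limit of $I+K$ is $\iota\cL\iota^*$ on $L^2_+$ and the identity on the complement. By \eqref{LW} it is invertible on symmetric functions. For small $\ep$, the operator $I+K$ has one negative eigenvalue away from zero and two eigenvalues near zero, and the rest of its spectrum is positive and away from zero. By translation invariance the two small eigenvalues vanish, with eigenfunctions $n^{1/2}\partial_l\bar F$. Furthermore $\langle\partial_l\bar F,\zeta_{j+}\rangle\to\delta_{jl}$ and, by \eqref{nbounds},
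\begin{equation}\label{gj}
g_j:=n^{-1/2}D\mathsf P_j(\bar F)\to2\iota(\partial_jq)\quad\text{in }L^2 .
\end{equation}
By \eqref{slope0}, $\langle(I+K)^{-1}g_1,g_1\rangle\to-\|Q\|^2<0$. Hence $I+K$ is coercive on $g_1^\perp$ modulo its kernel, and the inequality follows.

(c) The operator $D^2(\cH-c\cP_1)(\bar Z)$ is invertible on symmetric $L^2$ functions. It is $1-ck_1/\omega$ plus an operator that is small on both $L^2$ and $H^2$, and $1-ck_1/\omega\ge1/C$ for $|k|\ge1$. A Neumann series for the frequencies $|k|\ge1$ shows that the inverse preserves $H^2$. The implicit function theorem now gives the branch. The derivative $\partial_c\cP_1$ is a positive multiple of $\langle(I+K)^{-1}g_1,g_1\rangle$, and $\mathsf P_1(\bar F)\to\|Q\|^2$.
\end{proof}

Since the sequence is arbitrary, (b) and (c) hold for $\bar u_\ep$ whenever $\ep$ is small. Fix such an $\ep$. By (b) and \eqref{taylor}, if $\|v\|+\|\re v\|_\WW$ is small, then
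\begin{equation}\label{lyap}
\mathsf H(\bar F+v)-\mathsf H(\bar F)+C|\mathsf P_1(\bar F+v)-\mathsf P_1(\bar F)|^2+C\sum_j\langle v,\zeta_{j+}\rangle^2\asymp\|v\|^2 .
\end{equation}
The constants may depend on $\ep$, but they are locally uniform along the branch.

\begin{prop}\label{prop:orb}
Let $\bar Z$ be $\bar u_\ep$ or a nearby wave on its branch. Let $Z$ be a regular solution with $\|\eta(t)\|_{H^3}\le R$, and let $\delta=\|Z(0)-\bar Z\|$ be small. Then \eqref{small} holds for all $t$. There is a $C^1$ path $a$ such that $v=\mathcal S_\ep^{-1}(Z(t,\cdot+a)-\bar Z)$ satisfies
\begin{equation}\label{orb}
\langle v,\zeta_{j+}\rangle=0,\qquad\|v\|+|\dot a-(c,0)|\le C\delta,\qquad\|\re v\|_{H^{3/2}}\le C\delta^{1/4}.
\end{equation}
With $\alpha=(\ep^{-2}(\dot a_1-c),\ep^{-1}\dot a_2)$, we have for $\hat\psi\in C_c^\infty$
\begin{equation}\label{veq}
\ep^{-3}\frac d{dt}\langle v,\psi\rangle=D(\mathsf H-\alpha\cdot\mathsf P)(\bar F+v)[i\varpi\psi].
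\end{equation}
\end{prop}

\begin{proof}
While $Z$ stays near the orbit of $\bar Z$, the implicit function theorem defines $a$ by the orthogonality conditions, and \eqref{veq} is a rewriting of \eqref{Zeq}. Interpolation with the $H^3$ bound gives $\|\re v\|_\WW\le C\|\re v\|_{H^{3/2}}\le C\|v\|^{1/4}$. So \eqref{lyap} applies. Its left side is conserved, whence $\|v\|\le C\delta$. By continuity this persists for all time. Taking $\psi=\zeta_{j+}$ in \eqref{veq} gives $|\alpha|\le C\|v\|$.
\end{proof}

This proves Theorem \ref{main}(i).

\section{A Morawetz Inequality via the Airy Stress Function}

In this section $u$ satisfies \eqref{hyp}, and $a$ is the path of Proposition \ref{prop:orb}. Fix $\theta<\theta_1<\theta_2<1$ and a radial cutoff $\chi\in C_c^\infty(B_{\theta_1})$ equal to one on $B_\theta$. Our goal is the following.

\begin{prop}\label{prop:mor}
If $\delta$ is small enough, then as $t\to\infty$
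\begin{equation}\label{conc}
\int_{|x|\le\theta_1t}\frac{|x-a(t)|}{t}\,e\,dx\to0,
\end{equation}
and $\int\chi(x/t)\,m\,dx$ has a limit $\cP_\infty$ with $|\cP_\infty-\cP(\bar u_\ep)|\le C\delta$.
\end{prop}

Let $T$ be a large power of two. Divide $[T,2T]$ into equal intervals $I$ of length $T_1\asymp T^{0.995}$, and put
\[
N=T^{-0.48},\qquad\ell=T^{0.485},\qquad b=T^{-0.975},\qquad L=T^{0.99}.
\]
Each of $(N\ell)^{-1}$, $b\ell^2$, $L/T_1$, $T_1/(bL^2)$, $T_1/T$ and $TN^{13/6}$ is $O(T^{-0.005})$. Below, $\gamma>0$ is an exponent independent of $T$, which may decrease from line to line.

We use smooth radial multipliers of the form $\Pi(k/N)$ with values in $[0,1]$. Choose $\lo^2+\hi^2=1$, with $\lo=1$ for $|k|\le N$ and $\lo=0$ for $|k|\ge2N$. Let $\Pi_1$ equal one on $\{N/2\le|k|\le2N\}$ and be supported in $\{N/4\le|k|\le4N\}$. Let $\Pi_0$ have compact support and equal one on $\{|k|\le4N\}$.

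\subsection{Low frequencies}
Let $m_{\rm lo}$ and $S_{\rm lo}$ be the quadratic parts of $m$ and $S$, evaluated at $\lo u$. Put $m^\sharp=m-m_{\rm lo}$ and $S^\sharp=S-S_{\rm lo}$.

\begin{lemma}\label{lem:low}
We have $\partial_tm^\sharp+\Div S^\sharp=\mathcal R$ with $\int_0^{2T}\|\mathcal R\|_{L^1}dt\le CT^{-\gamma}$. For $\Pi\in\{\lo,\Pi_1\}$ and $t\le2T$,
\[
\|\Pi Z(t)\|^2\le\|\Pi Z(0)\|^2+CT^{-\gamma}.
\]
\end{lemma}

\begin{proof}
By \eqref{semi}, $\|\Pi_0\mathcal N_1\|_{L^1}+\|\nabla\Pi_0\mathcal N_2\|_{L^1}\le CN$. Since $\omega=|k|+O(|k|^3)$, Bernstein's inequality gives $\|(\partial_t+i|k|)\Pi_0Z\|\le CN^2$.

Strichartz's inequality \cite{St} states that $\|e^{-it|k|}f\|_{L^6(\R^{1+2})}\le C\||k|^{1/2}f\|$. Put $z(t)=\|\Pi_0(\eta,\nabla\xi)\|_{L^\infty}$. By Duhamel's formula and Bernstein's inequality, $\|z\|_{L^6}\le CN^{5/6}$ on every time interval of length $N^{-2}$. The mean of $z$ on such an interval is thus at most $CN^{7/6}$. As $N^{-2}\le T$,
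\[
\int_0^{2T}Nz\,dt\le CTN^{13/6}.
\]
The computation of Lemma \ref{lem:mom} for the linear system gives
\[
-\mathcal R=\lo\mathcal N_1\,\nabla\lo\xi+\lo\eta\,\nabla\lo\mathcal N_2 .
\]
Also $\frac12\frac d{dt}\|\Pi Z\|^2=\langle\Lambda^2\Pi\eta,\Pi\mathcal N_1\rangle+\langle G_0\Pi\xi,\Pi\mathcal N_2\rangle$. Hence $\|\mathcal R\|_{L^1}$ and $|\frac d{dt}\|\Pi Z\|^2|$ are both at most $CNz$.
\end{proof}

\subsection{The averaged stress}
Fix a real radial $g\in C_c^\infty(B_1)$ with $\int g^2=1$. Put $g_r=r^{-1}g(\cdot/r)$ and $g^x=g_\ell(\cdot-x)$. For one of the intervals $I$, write
\[
[f](x)=\int_I(g_\ell^2*f)(t,x)\,dt .
\]
A function of $x$ is called \emph{negligible} if its $L^1$ norm is $O(T_1T^{-\gamma})$, uniformly in $I$. We write $f\simeq f'$ if $f-f'$ is negligible. We write $f\preceq f'$ if $f\le Cf'+r$, where $r$ is negligible and $C$ depends only on $\sigma$.

Using the wave packet transform \cite{CF}, define
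\[
\ba(x,k)=\int_I\big|(g^x\hi Z)^\wedge(k)\big|^2dt,\qquad\be=\int\ba\,dk=[|\hi Z|^2].
\]
Let $\mathscr A$ be the list consisting of $\eta$, the functions $\mu_{jl}\eta$, and their first derivatives. Put
\[
w=\sum_{f\in\mathscr A}|f|,\qquad\bar w(x)=\sup_{I\times B_\ell(x)}w,\qquad\bd=[we],\qquad e_{\rm lo}=|\lo(\eta,\nabla\eta,U_0)|^2 .
\]
Then $\|w\|+\|w\|_{L^\infty}\le C\kappa_0$, and $\be$, $\bd$, $[S^\sharp]$, $[m^\sharp]$ are $O(T_1)$ in $L^1$. By the Cauchy--Schwarz inequality, $\sqrt{r\be}$ is negligible whenever $r\ge0$ is.

\begin{lemma}\label{lem:kin}
The following hold.
\begin{enumerate}
\item[(a)] $\bd\preceq\bar w\be$ and $[e]\preceq\be+[e_{\rm lo}]$.
\item[(b)] $\displaystyle[m^\sharp]\simeq\frac12\int\frac k\omega\,\ba\,dk$ and $\displaystyle\Big|[S^\sharp]-\frac12\int\Theta\,\hat k\otimes\hat k\,\ba\,dk\Big|\preceq\sqrt{\bd\be}+\bd\preceq\bar w^{1/2}\be$.
\item[(c)] The restriction of $\bd$ to $\{\be\le16b\}$ is negligible.
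\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda(k)$ be a product of powers of $N+|k|$ and $1+|k|$. Let $A$ be a symbol, possibly operator valued, with $|A|+N|\nabla A|\le C\lambda$. By Plancherel's theorem in both variables,
\begin{align*}
\int\|\lambda^{-1}(Ag^x-g^xA)f\|^2dx&\le C\iint|\hat g_\ell(k')|^2\frac{|A(k+k')-A(k)|^2}{\lambda(k+k')^2}|\hat f(k)|^2dk\,dk'\\
&\le C(N\ell)^{-2}\|f\|^2 .
\end{align*}
Suppose that $A'$ satisfies the same condition with $1/\lambda$, and that $f,f'$ are bounded in $L^\infty_tL^2_x$. Since $\int\|g^xf\|^2dx=\|f\|^2$, we obtain
\begin{equation}\label{rule}
[Af\cdot A'f'](x)\simeq\int_I\langle Ag^xf,A'g^xf'\rangle\,dt .
\end{equation}
In particular $[|Af|^2]\preceq[|f|^2]$ if $\lambda=1$, and
\begin{equation}\label{split}
[f\cdot f']\simeq[\lo f\cdot\lo f']+[\hi f\cdot\hi f'].
\end{equation}
When a symbol such as $\cT$, $\mu_{jl}$ or $G_0^{\pm1/2}$ acts on $\hi Z$, we may cut it off in $\{|k|<N\}$, and then \eqref{rule} applies. Cutting off only in $\{|k|<N/2\}$ does not affect the integrals against $\ba$, since $\int_{|k|<N/2}\ba\,dk$ is negligible by the same commutator estimate.

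(a) Since $1-\lo=\hi^2/(1+\lo)$, the local average of $|(1-\lo)(\eta,\nabla\eta,U_0)|^2$ is $\preceq\be$. Also $[|\mathbb PY|^2]\preceq[|Y|^2]\le C\kappa_0\bd$. By Bernstein's inequality $\int we_{\rm lo}\,dx\le CN$, so $[we_{\rm lo}]$ is negligible. In view of \eqref{U}, we get $\bd\preceq\bar w\be+\kappa_0^2\bd$, and the last term is absorbed. The bound for $[e]$ follows in the same way.

(b) Terms that are $x$-derivatives of functions bounded in $L^1$ gain a factor $1/\ell$, and so are negligible. Apply \eqref{split} to $m^0$, written with $U_0$, and then use \eqref{rule}. This gives the formula for $[m^\sharp]$.

For the stress, Lemma \ref{lem:mom} gives $|[S]-[S_2(\eta,U)]|\preceq\bd$. Apply \eqref{split} to $S_2(\eta,U)$. As $\|\lo\mathbb PY\|\le CN\|Y\|_{L^1}\le CN$, the low part is $\simeq[S_{\rm lo}]$. Replacing $U$ by $U_0$ in the high part costs $\preceq\sqrt{\bd\be}+\bd$. Define $\ba_1,\ba_2$ like $\ba$, with $Z_1,Z_2$ in place of $Z$. By \eqref{rule} and \eqref{S2}, it remains to show that
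\begin{equation}\label{equi}
\Big|\int\mu_{jl}(\ba_1-\ba_2)\,dk\Big|\preceq\sqrt{\bd\be}+\bd .
\end{equation}

The function $\hi\xi\cdot\hi\mu_{jl}\eta$ is $O(1/N)$ in $L^1$. Hence
\[
[\hi\xi_t\cdot\hi\mu_{jl}\eta]+[\hi\xi\cdot\hi\mu_{jl}\eta_t]\simeq0 .
\]
Insert \eqref{semi}. By \eqref{rule}, the linear terms give $\int\mu_{jl}(\ba_2-\ba_1)dk$, and the term with $\mathcal N_1$ is $\preceq\be^{1/2}[|Y|^2]^{1/2}$ in absolute value. In $[\hi\mathcal N_2\cdot\hi\mu_{jl}\eta]$ we may drop both factors $\hi$, because
\[
\|(1-\hi)\mathcal N_2\|+\|(1-\hi)\mu_{jl}\eta\|_{W^{1,\infty}}\le CN .
\]
After an integration by parts this term is $\preceq\bd$ in absolute value. This proves \eqref{equi}. The last inequality in (b) follows from (a).

(c) Let $\be'=\sum_{f\in\mathscr A}[|\hi f|^2]$. Then $\be'\le C\be+r$ with $r\ge0$ negligible. On $\{\be\le16b,\ r>b\}$ we have $\be\le16r$, so $\bd$ is negligible there by (a). It remains to treat $\mathcal G=\{\be\le16b,\ r\le b\}$, on which $\be'\le Cb$.

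We know that $\eta$ is bounded in $H^3$ and $\eta_t$ is bounded in $H^{-1/2}$. By interpolation, the functions $\hi f$, $f\in\mathscr A$, are uniformly H\"older continuous in $(t,x)$ with exponent $1/7$. Let $w_0=T^{-0.0001}$, and suppose that $w(t,x')>w_0$ for some $t\in I$. Since $|(1-\hi)f|\le CN$, some $f\in\mathscr A$ satisfies
\[
\int_I\int_{B_1(x')}|\hi f|^2\ge w_0^{23}/C .
\]
As $|\nabla g_\ell|\le C\ell^{-2}$, this implies
\[
g_\ell^2(x'-x)\le Cw_0^{-23}b+C\ell^{-4}\qquad(x\in\mathcal G).
\]
Integrate over $x\in\mathcal G\cap B_\ell(x')$. Splitting $we$ according to whether $w\le w_0$ or $w>w_0$, we obtain
\[
\int_{\mathcal G}\bd\,dx\le C\big(w_0+w_0^{-23}b\ell^2+\ell^{-2}\big)T_1\le CT_1T^{-\gamma}.\qedhere
\]
\end{proof}

The lemma gives no sign for $[S^\sharp]$ where $\be$ is large. The conservation law supplies it, through the next lemma, which is proved in the Appendix. We write $r^-=\max(-r,0)$.

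\begin{lemma}\label{lem:airy}
Let $\Sigma$ be a smooth field of symmetric $2\times2$ matrices on $[-2,2]^2$. Let $b>0$ and $1<r<2$. Then, with all norms taken on this square,
\[
-\int g^2\Sigma_{22}\le C_r\Big(\|\Div\Sigma\|_{L^1}+\|(\tr\Sigma)^-\|_{L^r}+\int_{\{\tr\Sigma\le2b\}}\Sigma_{22}^-+\frac{\|\Sigma\|_{L^1}^2}{b}\Big).
\]
\end{lemma}

\begin{prop}\label{prop:pos}
Let $\Sigma=[S^\sharp]$. The restriction of $\lambda_{\min}(g_L^2*\Sigma)^-$ to $\{|x|\le T^2\}$ is negligible.
\end{prop}

\begin{proof}
Since $\Theta\ge1$ and $\kappa_0$ is small, Lemma \ref{lem:kin}(b) gives $\tr\Sigma\ge\frac14\be-r_1$ with $r_1\ge0$ negligible. So $(\tr\Sigma)^-$ is negligible. On $\{\tr\Sigma\le2b\}$ we have $\be\le16b$ or $\be\le8r_1$. Hence, by Lemma \ref{lem:kin}(b) and (c), the function
\[
r_2=\mathbf 1_{\{\tr\Sigma\le2b\}}\lambda_{\min}(\Sigma)^-
\]
is negligible. By Lemma \ref{lem:low}, $\|\Div\Sigma\|_{L^1}\le C$.

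Apply Lemma \ref{lem:airy} on the square of side $4L$ centered at $x$ whose axes are eigenvectors of $(g_L^2*\Sigma)(x)$. With $\av$ the average over $B_{3L}(x)$, we get
\[
\lambda_{\min}(g_L^2*\Sigma)^-\le C_r\Big(L\av|\Div\Sigma|+\big(\av((\tr\Sigma)^-)^r\big)^{1/r}+\av r_2+\frac{(\av|\Sigma|)^2}b\Big).
\]
Integrate over $|x|\le T^2$. The first and last terms contribute $O(L)$ and $O(T_1^2/(bL^2))$, and the third is negligible. Since $|\Sigma|\le CT$, H\"older's inequality bounds the contribution of the second term by $CT^{5(1-1/r)}(T_1T^{-\gamma})^{1/r}$. This suffices when $r$ is close to one.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mor}}

\emph{Step 1: the momentum identity.}
Let $X(t,x)$ be a bounded continuous vector field with $|\nabla_{t,x}X|\le C/t$. Suppose that $\nabla_{t,x}X(\cdot,x)$ oscillates by $O(T^{-1-\gamma})$ on each $I$. On $[T,2T]$ put
\[
M_T(t)=\int X\cdot(g_\ell^2*m^\sharp)\,dx .
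\]
This is uniformly bounded. If $t_I$ is the midpoint of $I$, Lemma \ref{lem:low} shows that the increment of $M_T$ over $I$ is
\begin{equation}\label{incr}
\int\big(\nabla X(t_I):[S^\sharp]+\partial_tX(t_I)\cdot[m^\sharp]\big)dx+O\Big(T_1T^{-1-\gamma}+\int_I\|\mathcal R\|_{L^1}dt\Big).
\end{equation}
The errors are summable over all $I$ and $T$.

The jumps $M_{2T}(2T)-M_T(2T)$ are summable as well. Indeed, the commutators of $X$ with $\lo$ and $\Pi_1$ have norm $O(1/(NT))$ on $L^2$. Therefore
\begin{equation}\label{MT}
M_T=\int X\cdot m\,dx-\langle X\eta,\lo^2\nabla\xi\rangle+O(T^{-\gamma}).
\end{equation}
The symbols $\lo^2$ for $T$ and $2T$ differ only where $\Pi_1=1$. So the jump is at most $C\|\Pi_1Z(2T)\|^2+CT^{-\gamma}$ in absolute value. By Lemma \ref{lem:low} we may replace $Z(2T)$ by $Z(0)$. The sum over $T$ converges, because the supports of the multipliers $\Pi_1$ have bounded overlap.

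\emph{Step 2: the multiplier.}
Let $\Xi$ be smooth and concave, with $\Xi(r)=r$ on $[0,\theta_1]$ and $\Xi$ constant on $[\theta_2,\infty)$. Let $r_0=(\theta-c)/4$, and let $\kappa>0$ be small. Choose a nondecreasing function $\rho$, smooth on $(0,\infty)$, such that $r\rho'\le\kappa\rho$, $\rho$ is a positive multiple of $r^\kappa$ near zero, and $\rho=1$ on $[r_0,\infty)$. Let $\chi_0\in C_c^\infty(B_{2r_0})$ equal one on $B_{r_0}$. Let $\bar a$ be the piecewise linear interpolant of $a$ at the endpoints of the intervals $I$. With $z=(x-\bar a)/t$, set
\[
X=\Xi\Big(\frac{|x|}t\Big)\frac x{|x|}-\big(1-\rho(|z|)\big)z-\chi_0(z)\Big(\frac{\bar a}t-(c,0)\Big).
\]
For large $t$, both $\bar a/t$ and $\dot{\bar a}$ are within $C\delta$ of $(c,0)$. On $\{|z|\le r_0\}$ we have $X=(c,0)+\rho(|z|)z$, so the gradient of $X$ vanishes at $z=0$. The field $X$ satisfies the conditions of Step 1.

Put $W=\rho(|z|)\,\Xi'(|x|/t)$. Computing separately for $|z|\le r_0$, $r_0\le|z|\le2r_0$ and $|z|\ge2r_0$, we find for small $\kappa$ and $\delta$
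\[
\nabla X=\frac Wt(I+J)+A,\qquad\partial_tX=-\frac Wt\,\mathbf y,\qquad|J|\le\kappa+C\delta,\quad|\mathbf y|\le\theta_2,
\]
where
\[
A=\Big(\frac{\Xi(|x|/t)}{|x|}-\frac{\Xi'(|x|/t)}t\Big)\frac{x^\perp\otimes x^\perp}{|x|^2}\ge0 .
\]

We have $|A|\le C/(T+|x|)$ and $|\nabla A|\le CT^{-2}$. In $\int A:[S^\sharp]$ we may therefore replace $[S^\sharp]$ by $g_L^2*[S^\sharp]$ and discard $\{|x|>T^2\}$, at a cost $O(T_1LT^{-2})$. By Proposition \ref{prop:pos},
\[
\int A:[S^\sharp]\,dx\ge-CT_1T^{-1-\gamma}.
\]

For the other terms, \eqref{disp} gives
\[
\Theta\,\hat k\cdot(I+J)\hat k-\mathbf y\cdot k/\omega\ge1-|J|-\theta_2\ge\tfrac12(1-\theta_2).
\]
Where $|x-\bar a(t_I)|\ge5T_1$, \eqref{orb} and the Riemann--Lebesgue lemma give $\bar w\le C\delta^{1/4}+o(1)$ as $T\to\infty$. There the error in Lemma \ref{lem:kin}(b) can be absorbed. On the remaining disc $W\le C(T_1/T)^\kappa$, so all contributions from it are $O(T_1T^{-1-\gamma})$. The integral in \eqref{incr} is thus at least
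\[
\frac1{CT}\int W(t_I)\,\be\,dx-CT_1T^{-1-\gamma}.
\]
Summing, we arrive at the Morawetz inequality
\begin{equation}\label{mor}
\sum_T\sum_I\frac1T\int W(t_I,x)\,\be(x)\,dx<\infty .
\end{equation}

\emph{Step 3: consequences.}
By Lemma \ref{lem:low}, $\sup_{t\le2T}\|\lo Z(t)\|\to0$ as $T\to\infty$. The weight $W_1=\Xi'(|x|/t)|x-a|/t$ satisfies $W_1\le CW+CT_1/T$ and $|\nabla_{t,x}W_1|\le C/t$. By \eqref{mor} and Lemma \ref{lem:kin}(a), the means of $\int W_1h\,dx$ over $[T,2T]$ tend to zero. Lemma \ref{lem:flux} and \eqref{taub} now give \eqref{conc}.

Next apply Step 1 to $\chi(x/t)$ times a constant vector. On the support of $\nabla\chi(x/t)$ we have $W=1$, and $|[S^\sharp]|+|[m^\sharp]|\preceq\be$ by Lemma \ref{lem:kin}. By \eqref{mor}, the increments \eqref{incr} are absolutely summable. Inside each $I$, the function $M_T$ oscillates by $O(T^{-\gamma})$. So $M_T(t)$ converges as $t\to\infty$, and by \eqref{MT} so does $\int\chi(x/t)m\,dx$. Finally, $m^0$ and $m^1$ are bounded quadratic maps from $\mathscr F$ to $L^1$. Hence \eqref{orb} gives $|\cP_\infty-\cP(\bar u_\ep)|\le C\delta$. \qed

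\section{Asymptotic Stability via the Virial Identity}

We first cut away the radiation. From now on $\chi$ stands for $\chi(x/t)$, and $o(1)$ refers to $t\to\infty$. Let $A_t=\{\theta t<|x|<\theta_1t\}$. Fix $\varrho\in C_c^\infty(A_1)$ with $\int\varrho=1$, and put
\[
\xi_A(t)=t^{-2}\int\varrho(x/t)\,\xi\,dx,\qquad\tilde u=(\tilde\eta,\tilde\xi)=\big(\chi\eta,\ \chi(\xi-\xi_A)\big).
\]
A tilde marks the quantities computed from the state $\tilde u$.

\begin{lemma}\label{lem:loc}
Let $u$ be a regular solution satisfying \eqref{small} and \eqref{conc}, where $\sup|\dot a|<\theta$.
\begin{enumerate}
\item[(a)] $\|\tilde U-\chi U\|\to0$, $\cH(\tilde u)=\int\chi h+o(1)$ and $\cP(\tilde u)=\int\chi m+o(1)$.
\item[(b)] For fixed $y\in L^2\cap\WW$, both $\langle\tilde Z-Z,y(\cdot-a)\rangle$ and $\langle D\cH(\tilde Z)-D\cH(Z),y(\cdot-a)\rangle$ tend to zero.
\item[(c)] There is a function $\mathcal I(t)=o(t)$ with $\mathcal I'=\cV(\tilde u)-\dot a\cdot\cP(\tilde u)+o(1)$.
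\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{conc}, $\int_{A_t}e\to0$. Poincar\'e's inequality gives
\begin{equation}\label{poinc}
\|\varphi-\xi_A\|_{L^2(A_t\times(0,1))}+\|\xi-\xi_A\|_{L^2(A_t)}=o(t).
\end{equation}
So $\varphi^\chi=\chi(\varphi-\xi_A)$ satisfies $\|\nabla_{x,s}\varphi^\chi-\chi U\|\to0$. For $\psi$ vanishing at $s=1$, test \eqref{weak} with $\chi\psi$ to get
\[
\int\tilde{\mathbf A}\chi U\cdot\nabla_{x,s}\psi=\int(\tilde{\mathbf A}-\mathbf A)\chi U\cdot\nabla_{x,s}\psi-\int\mathbf AU\cdot\psi\nabla_{x,s}\chi=o(1)\|\nabla_{x,s}\psi\| .
\]
The choice $\psi=\tilde\varphi-\varphi^\chi$ yields $\|\tilde U-\chi U\|\to0$. Hence the densities $h$, $m^0$, $S^0$ of $\tilde u$ and $u$ differ by $o(1)$ in $L^1(B_{\theta t})$, and those of $\tilde u$ are $o(1)$ in $L^1$ outside this disc. This proves (a).

For (b), write the two pairings with \eqref{weak} and $Z_2=\cT^*U$. The terms $(\eta,\nabla\eta,U,\mathbf AU)$ are bounded in $L^2$, and $(h_\eta,h_{\nabla\eta})$ is bounded in $L^1+L^2$. Their values for $u$ and $\tilde u$ differ by $o(1)$ in these norms on $B_{\theta t}$. They are tested against translates by $a$ of fixed functions, in $L^2$ and in $L^2\cap C_0$ respectively. Since $\theta t-|a|\to\infty$, (b) follows.

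For (c), take
\[
\mathcal I=\int\chi\,(x-a)\cdot m\,dx+\int\tilde\xi\,\mu\tilde\eta\,dx .
\]
The first integral is $o(t)$ by \eqref{conc}. By Lemma \ref{lem:mom} its derivative is $\int\tr\tilde S^0-\dot a\cdot\cP(\tilde u)+o(1)$, since the terms with derivatives of $\chi$ are bounded by $C\int_{A_t}e$.

By \eqref{conc} and \eqref{poinc}, $\|\nabla\varphi^\chi\|_{L^1}=o(t)$. The Sobolev inequality in $\R^2$, applied to $\int_0^1\varphi^\chi ds$, gives $\|\varphi^\chi\|+\|\tilde\xi\|=o(t)$. So the second integral is also $o(t)$. Next,
\[
\dot\xi_A=t^{-2}\int\varrho(x/t)\,\xi_t\,dx-t^{-3}\int\big(\Div(x\varrho)\big)(x/t)\,(\xi-\xi_A)\,dx=o(1/t),
\]
by \eqref{weak} and \eqref{poinc}. Thus $\|\tilde\xi_t-\chi\xi_t\|=o(1)$ and $\|\tilde\eta_t-\chi\eta_t\|=O(1/t)$. The derivative of the second integral is therefore
\[
\int\mathbf AU\cdot\nabla_{x,s}(\chi\mu\varphi^\chi)-\int\big(h_\eta\,\chi\mu\tilde\eta+h_{\nabla\eta}\cdot\nabla(\chi\mu\tilde\eta)\big)+o(1).
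\]
By (a), this is the second integral in the definition of $\cV(\tilde u)$, up to $o(1)$.
\end{proof}

Applied to a solitary wave, (c) gives the Pohozaev identity
\begin{equation}\label{poh}
\cV(\bar Z_c)=c\,\cP_1(\bar Z_c).
\end{equation}
The next lemma provides a corrector that removes the linear term from the expansion of $\mathsf V$.

\begin{lemma}\label{lem:corr}
Along an admissible sequence, let $y$ be the symmetric solution of $D^2\mathsf H(\bar F)y=D\mathsf V(\bar F)$. Then $y$ converges in $L^2$, is bounded in $\WW$, and satisfies $D\mathsf P(\bar F)y=\mathsf P(\bar F)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:multi}, $D\mathsf N(\bar F)$ and $D\mathsf N'(\bar F)$ converge in $L^2$ and are bounded in $\WW$. Hence $n^{1/2}\bar F=-n^{-1/2}D\mathsf N(\bar F)$ converges in $L^2$. So do
\[
n^{1/2}y=(I+K)^{-1}\big(\tfrac{n'}n\,n^{1/2}\bar F+n^{-1/2}D\mathsf N'(\bar F)\big)
\]
and $y$. With $M=n^{-1}D^2\mathsf N(\bar F)$ we can also write
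\[
(I+\mathbf 1_{|k|>r}M)y=\tfrac{n'}n\bar F+n^{-1}D\mathsf N'(\bar F)-\mathbf 1_{|k|\le r}My .
\]
For fixed $r$ the right side is bounded in $L^2\cap\WW$. By \eqref{nbounds}, $\mathbf 1_{|k|>r}M$ has norm at most $\frac12$ on $L^2$ and on $\WW$ when $r$ is large and $\ep$ is small. So $y$ is bounded in $\WW$.

Differentiating \eqref{poh} and the equation of the wave in $c$ gives
\[
D(\cV-c\cP_1)(\bar Z)\,\partial_c\bar Z=\cP_1(\bar Z),\qquad D^2(\cH-c\cP_1)(\bar Z)\,\partial_c\bar Z=D\cP_1(\bar Z).
\]
Pairing the second identity with $\mathcal S_\ep y$ yields $D\mathsf P_1(\bar F)y=\mathsf P_1(\bar F)$. The second components vanish by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
\emph{Step 1: the limiting wave.}
By Proposition \ref{prop:mor} and Lemma \ref{lem:hess}(c), there is $\mathbf c_\infty$ with $|\mathbf c_\infty-(c,0)|\le C\delta$ and $\cP(\bar u_{\mathbf c_\infty})=\cP_\infty$. Rotate the coordinates so that $\mathbf c_\infty$ points along the $x_1$-axis. From now on $c=|\mathbf c_\infty|$, and $\bar Z=\mathcal S_\ep\bar F$ denotes this wave.

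The distance from $Z(0)$ to $\bar Z$ tends to zero with $\delta$. Let $a$, $v$, $\alpha$ be given by Proposition \ref{prop:orb} for $\bar Z$. The new path stays at a bounded distance from the old one, so \eqref{conc} still holds. Put
\[
\tilde v=\mathcal S_\ep^{-1}\big(\tilde Z(t,\cdot+a)-\bar Z\big),\qquad V=n^{1/2}\tilde v,\qquad\varsigma=\limsup_{t\to\infty}\big(\|V\|+\|\re\tilde v\|_\WW\big).
\]
By Lemma \ref{lem:loc}(a), \eqref{U} and \eqref{orb}, the number $\varsigma$ tends to zero with $\delta$, for fixed $\ep$, $R$, $\theta$. Lemma \ref{lem:loc} also gives
\begin{equation}\label{constr}
\mathsf P(\bar F+\tilde v)\to\mathsf P(\bar F),\qquad\tilde v-v\rightharpoonup0,\qquad\langle\tilde v,\zeta_{j+}\rangle\to0,
\end{equation}
and, for $\hat\psi\in C_c^\infty$,
\begin{equation}\label{veq2}
\ep^{-3}\frac d{dt}\langle v,\psi\rangle=D(\mathsf H-\alpha\cdot\mathsf P)(\bar F+\tilde v)[i\varpi\psi]+o(1).
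\end{equation}
It suffices to prove that $\|\tilde v(t)\|\to0$. Indeed, (iii) then follows from Lemma \ref{lem:loc}(a), and the weak convergence follows from \eqref{constr}. Taking $\psi=\zeta_{j+}$ in \eqref{veq2} gives $\alpha\to0$.

By \eqref{lyap} and \eqref{constr}, the function $J=\int\chi h\,dx-\cH(\bar Z)$ satisfies
\[
C^{-1}\|\tilde v\|^2-o(1)\le J\le C\|\tilde v\|^2+o(1).
\]
By Lemma \ref{lem:flux} and \eqref{taub}, it is therefore enough to show that
\begin{equation}\label{goal}
\frac1T\int_T^{2T}\|V\|^2dt\to0\qquad(T\to\infty).
\end{equation}

\emph{Step 2: the covariance.}
Suppose that the theorem is false. Then there is a sequence $\ep\to0$ such that, for each $\ep$ and some $R$ and $\theta$, \eqref{goal} fails for solutions with arbitrarily small $\delta$. Choose one such solution for each $\ep$, with $\delta$ so small that $\varsigma\le\ep$ and that the limiting waves $\bar Z$ form an admissible sequence. Below, the constants in $O(\cdot)$ are independent of $\ep$, while $o(1)$ still refers to $t\to\infty$ at fixed $\ep$.

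For each $\ep$, pick $T_j\to\infty$ along which the means in \eqref{goal} tend to some $d>0$. For bounded $f(t)$, let $\MM f$ be the limit of $T_j^{-1}\int_{T_j}^{2T_j}f\,dt$ along a fixed free ultrafilter. The functional $\MM$ is linear and positive. It vanishes on functions that are $o(1)$ and on bounded derivatives of functions that are $o(t)$. Define $\Gamma_\ep$ by
\[
\langle\Gamma_\ep f,f'\rangle=d^{-1}\MM\big(\langle V,f\rangle\langle V,f'\rangle\big).
\]
By Bessel's inequality, $\Gamma_\ep\ge0$ has trace at most one. By finite rank approximation, $\MM\langle MV,V\rangle=d\tr(M\Gamma_\ep)$ for compact $M$. Along a subsequence, $\Gamma_\ep$ converges weak-$*$ in the trace class to some $\Gamma_0\ge0$. Then
\[
\Gamma(f,f')=\langle\Gamma_0\iota f,\iota f'\rangle
\]
is a compact nonnegative form on $E^*$.

\emph{Step 3: $\Gamma$ vanishes.}
For $f\in\mathscr D$, \eqref{veq2} and \eqref{taylor} give
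\[
\ep^{-3}\frac d{dt}\langle v,f_+\rangle=\langle V,(I+K)n^{1/2}i\varpi f_+\rangle+\sum_j\alpha_j\langle\partial_j(\bar F+\tilde v),f_+\rangle+O(\|V\|^2)+o(1).
\]
As $\ep\to0$, we have $(I+K)n^{1/2}i\varpi f_+\to\frac12\iota(\cL\partial_1f)$ in $L^2$ and $\langle\partial_j\bar F,f_+\rangle\to\langle\partial_jQ,f\rangle$. The left side vanishes for $f=\zeta_1,\zeta_2$. Solving for $\alpha$, we obtain
\begin{equation}\label{alpha}
\alpha_j=\langle V,l_j\rangle+O(\|V\|^2)+o(1),\qquad l_j\to-\tfrac12\iota(\cL\partial_1\zeta_j)\ \text{ in }L^2 .
\end{equation}
Substituting back gives
\[
\ep^{-3}\frac d{dt}\langle v,f_+\rangle=\langle V,l_f\rangle+O(\|V\|^2)+o(1),\qquad l_f\to-\tfrac12\iota(B'f)\ \text{ in }L^2 .
\]
Here $l_j$ and $l_f$ do not depend on $t$. Also $\langle v,f_+\rangle=\langle V,n^{-1/2}f_+\rangle+o(1)$. Apply $\MM$ to the derivative of the bounded function $\langle v,f_+\rangle\langle v,f'_+\rangle$, and divide by $d$. Since $\MM\|V\|^3\le\ep d$, the limit $\ep\to0$ yields \eqref{inv}.

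By \eqref{constr}, $\Gamma(\zeta_j,\zeta_j)=0$. By \eqref{constr} and \eqref{nbounds},
\[
\langle V,g_j\rangle=-\mathsf P_j(\tilde v)+o(1)=O(\|V\|^2)+o(1),
\]
so \eqref{gj} gives $\Gamma(\partial_jq,\partial_jq)=0$. As $\Gamma\ge0$, Proposition \ref{prop:rigid} applies, and $\Gamma=0$. In other words, the compression of $\Gamma_0$ to $L^2_+$ vanishes.

\emph{Step 4: the virial identity.}
Lemma \ref{lem:loc}(c) and \eqref{constr} give
\[
\MM\,\mathsf V(\bar F+\tilde v)=\MM\alpha\cdot\mathsf P(\bar F).
\]
By \eqref{veq2}, $\MM\big(D(\mathsf H-\alpha\cdot\mathsf P)(\bar F+\tilde v)y\big)=0$ whenever $\hat y\in C_c^\infty(\R^2\setminus\{0\})$. By density this holds for all $y\in L^2\cap\WW$. Take $y$ from Lemma \ref{lem:corr} and subtract the two identities. Since $D\mathsf P(\bar F)y=\mathsf P(\bar F)$, we get
\[
\MM\Big(\mathsf V(\bar F+\tilde v)-D\mathsf H(\bar F+\tilde v)y+\sum_j\alpha_j\langle\tilde v,k_j\varpi^{-1}y\rangle\Big)=0 .
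\]
Expand in $\tilde v$. The constant term vanishes by \eqref{poh}, and the linear term vanishes by the choice of $y$. Using \eqref{taylor} and \eqref{alpha}, we obtain
\begin{equation}\label{final}
\MM\Big(\tfrac12\langle n'\tilde v,\tilde v\rangle+\langle K'V,V\rangle\Big)=O(\ep d),
\end{equation}
where the symmetric operator $K'$ is defined by
\[
\langle K'V,V\rangle=\tfrac12D^2\mathsf N'(\bar F)[\tilde v,\tilde v]-\tfrac12D^3\mathsf N(\bar F)[y,\tilde v,\tilde v]+\sum_j\langle V,l_j\rangle\langle V,n^{-1/2}k_j\varpi^{-1}y\rangle .
\]
By Lemmas \ref{lem:hess}(a) and \ref{lem:corr} and by \eqref{nbounds}, $K'$ converges in norm to a compact symmetric operator $K_0'$ that vanishes on $(L^2_+)^\perp$. Since $n'\ge n$, the first term in \eqref{final} contributes at least $d/2$. Dividing by $d$ and letting $\ep\to0$ gives
\[
\tr(K_0'\Gamma_0)\le-\tfrac12 .
\]
By Step 3 this trace is zero. The contradiction proves the theorem.
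\end{proof}

\appendix
\section*{Appendix}

We prove the two lemmas that were postponed.

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Let $E_1=1+\|\nabla Z_2\|^2$. Since $H^{3/2}\cdot H^1\subset H^1$ in $\R^2$, \eqref{U} gives $\|Y\|_{H^1}\le C\kappa_0\|Z_2\|_{H^1}$. Hence $\|\eta_t\|_{H^{1/2}}^2+\|\nabla\xi\|_{H^{1/2}}^2\le CE_1$. By \eqref{WW} and Bernoulli's law, on the surface
\[
|\xi_t|+|\Phi_t|\le C\big(|\nabla\xi|^2+\eta_t^2+|\eta|+|\nabla^2\eta|\big).
\]
As $H^{1/2}\subset L^4$, the right side has $L^2$ norm at most $CE_1$. By \eqref{semi},
\[
\frac d{dt}\langle\nabla\eta,\nabla\xi\rangle=\|\nabla Z_2\|^2+\langle\nabla Y,\nabla U_0\rangle-\langle\Delta\eta,\xi_t\rangle\ge E_1-1-C\kappa_0E_1 .
\]
The quantity $\langle\nabla\eta,\nabla\xi\rangle$ is bounded, by \eqref{small}. Thus $\int_t^{t'}E_1\le C(1+t'-t)$.

The local energy law \cite{BO} is
\[
\partial_th=\Div\Big(\int_{-1}^\eta\Phi_t\nabla\Phi\,dx_3+\frac{\sigma\eta_t\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\Big).
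\]
So it is enough to show that $\|\Phi_t\|_{L^2(\Omega)}\le CE_1$. Let $f\ge0$ be the bounded solution of $-\Delta_{x,x_3}f=1$ in $\Omega$ that vanishes on the surface and satisfies $\partial_{x_3}f=0$ on the bottom. The surface is uniformly $C^{1,1/2}$, so the Schauder estimates bound the gradient of $f$. The function $\Phi_t$ is harmonic and satisfies the Neumann condition on the bottom. Green's formula gives
\[
\int_\Omega\Phi_t^2+2\int_\Omega f|\nabla_{x,x_3}\Phi_t|^2=\int_{x_3=\eta}\Phi_t^2\,|\partial_nf|\le CE_1^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:airy}]
Let $\mathcal E$ be any number larger than $\|\Div\Sigma\|_{L^1}+\|(\tr\Sigma)^-\|_{L^r}$. It suffices to prove the inequality with $\mathcal E$ in place of these two terms. Put $M=\|\Sigma\|_{L^1}$. We may assume that $\mathcal E\le M$ and $b\ge C_0M$ for a large constant $C_0$, since otherwise the inequality is trivial.

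\emph{Step 1: the Airy function.}
Choose $f$ and $\vartheta$ in $C_c^\infty(B_4)$ such that $f=\Div\Sigma$ and $\vartheta\ge(\tr\Sigma)^-$ on the square, and $\|f\|_{L^1}+\|\vartheta\|_{L^r}\le\mathcal E$. Let $\Delta^{-1}$ be the Newtonian potential, let $F=\Delta^{-1}f$, and put
\[
\Sigma'=-\nabla F-\nabla F^{T}+(\Div F)I+\cof D^2\Delta^{-1}\vartheta .
\]
Then $\Div\Sigma'=-f$ and $\tr\Sigma'=\vartheta$. By the inequalities of Young and Calder\'on--Zygmund, $\|\Sigma'\|_{L^1}\le C_r\mathcal E$. The field $\Sigma+\Sigma'$ is symmetric and divergence free on the square, so it equals $\cof D^2\phi$ for a smooth $\phi$. Thus
\[
\phi_{11}=(\Sigma+\Sigma')_{22},\qquad\Delta\phi=\tr(\Sigma+\Sigma')\ge0 .
\]
In two dimensions $W^{2,1}$ embeds in $H^1\cap L^\infty$. After subtracting an affine function, we have $\|\phi\|_{H^1}+\|\phi\|_{L^\infty}\le CM$.

\emph{Step 2: sup-convolution.}
For $|x_1|,|z|\le1$ define
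\[
\phi^b(x_1,z)=\max_{|x_2|\le2}\Big(\phi(x_1,x_2)-\frac b2(x_2-z)^2\Big).
\]
If $\mathcal M$ is the maximal function in the second variable, then $0\le\phi^b-\phi\le C(\mathcal M\phi_2)^2/b$. Hence
\[
\|\phi^b-\phi\|_{L^1([-1,1]^2)}\le CM^2/b .
\]
Since $b\ge C_0M$, every maximizer $x_2$ is interior. It satisfies
\[
z=x_2-\phi_2(x_1,x_2)/b,\qquad\phi_{22}(x_1,x_2)\le b .
\]
The function $\phi^b$ is semiconvex. So its distributional derivative $\partial_1^2\phi^b$ dominates the pointwise derivative $\phi^b_{11}$, which exists almost everywhere. At such a point $\phi^b_{11}(x_1,z)\ge\phi_{11}(x_1,x_2)$, because $\phi(\cdot,x_2)-\frac b2(x_2-z)^2$ touches $\phi^b(\cdot,z)$ from below.

Let $\mathcal G=\{\phi_{11}<0,\ \phi_{22}\le b\}$. As $\Delta\phi\ge0$, we have $0<\phi_{11}^-\le\phi_{22}\le b$ on $\mathcal G$. So the derivative of $x_2\mapsto x_2-\phi_2/b$ lies in $[0,1]$ there. The area formula on each line $x_1=\text{const}$ gives $\int(\phi^b_{11})^-\le\int_{\mathcal G}\phi_{11}^-$. Therefore
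\[
-\int g^2\phi_{11}\le-\int\phi^b\,\partial_1^2(g^2)+\frac{CM^2}b\le C\int_{\mathcal G}\phi_{11}^-+\frac{CM^2}b .
\]

\emph{Step 3: conclusion.}
On $\mathcal G\cap\{\tr\Sigma\le2b\}$ we use $\phi_{11}^-\le\Sigma_{22}^-+|\Sigma'|$. On the rest of $\mathcal G$ we have $\Delta\phi\le b$ and $\tr\Sigma>2b$, so $|\tr\Sigma'|\ge b\ge\phi_{11}^-$. Together with $\Sigma_{22}=\phi_{11}-\Sigma'_{22}$ and $\|\Sigma'\|_{L^1}\le C_r\mathcal E$, this proves the lemma.
\end{proof}

\end{document}
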